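\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Finite-size corrections for a random-bond Ising model}
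\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising model on the square lattice with independent ferromagnetic couplings, drawn from an explicit one-parameter family of self-dual laws which includes an i.i.d.\ model. On a cylinder of any circumference~$L$, we express the quenched free energy and the first gaps of the Lyapunov spectrum through explicit integrals of dimension at most~$L$.

From these formulas, we derive the finite-size behavior that field theory predicts for the disordered Ising model. The free energy obeys the Bl\"ote--Cardy--Nightingale formula with effective central charge~$\frac12$, and the scaling dimensions of the spin and of the energy are
\[
\frac18+\frac1{16\log L}\qquad\text{and}\qquad 1+\frac1{2\log L}\,,
\]
all three up to~$o(1/\log L)$. The disorder has fixed strength, and no perturbative expansion is involved.
\end{abstract}

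\maketitle

\section{Introduction}

\subsection{Background on finite-size corrections}

Place a critical two-dimensional lattice model on an infinite cylinder of circumference~$L$. Write~$f_L$ for the logarithm of its partition function per site, and~$\xi$ for the correlation length of a field of scaling dimension~$x$. Conformal field theory predicts~\cite{BCN,Aff,Car84} that
\begin{equation}\label{eq:CFT}
f_L=f_\infty+\frac{\pi v\,c}{6L^2}+o(L^{-2})\qquad\text{and}\qquad\frac1\xi=\frac{2\pi v\,x}{L}+o(L^{-1})\,,
\end{equation}
where~$c$ is the central charge and~$v$ is an anisotropy factor, equal to~$1$ for an isotropic model.

For periodic planar dimer and Ising models, corrections of this kind are well understood. They were computed for the square-lattice Ising model by Ferdinand and Fisher~\cite{FF}, for large classes of graphs in the torus by Kenyon, Sun and Wilson~\cite{KSW}, and in the Klein bottle by Cimasoni~\cite{Cim}, whose work is our starting point. Giuliani and Mastropietro~\cite{GM} obtained~$c=\frac12$ for weak non-integrable perturbations of the Ising model. These results show that the corrections are insensitive to the details of the model. However, they all rely on translation invariance, which reduces the computation to Fourier modes. It is natural to ask what remains of this universality when the couplings are random.

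\subsection{Background on the random-bond Ising model}

For the planar Ising model, bond disorder is the borderline case of the Harris criterion~\cite{Har}. The replica computations of Dotsenko and Dotsenko~\cite{DD}, Shalaev~\cite{Shal}, Shankar~\cite{Shan} and Ludwig~\cite{Lud} predict that it is marginally irrelevant: the exponents are those of the pure model, but the power laws acquire universal logarithmic factors. At criticality, the~$q$-th moment of the spin correlation at distance~$r$ should behave as~$r^{-q/4}(\log r)^{q(q-1)/8}$, so that its typical value is~$r^{-1/4}(\log r)^{-1/8}$. The energy correlation should decay as~$r^{-2}(\log r)^{-1}$, which accounts for the double logarithm predicted for the specific heat.

On a cylinder, the eigenvalues of the transfer matrix are replaced by Lyapunov exponents, see~\cite{JC}. By the argument of Cardy~\cite{Car86}, the logarithmic factors above turn into corrections of order~$1/\log L$ to the scaling dimensions. Together with the computation of the effective central charge by Ludwig and Cardy~\cite{LC}, this leads to the prediction that~\eqref{eq:CFT} holds with
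\begin{equation}\label{eq:pred}
c=\frac12\,,\qquad x_\sigma=\frac18+\frac1{16\log L}+\cdots\,,\qquad x_\varepsilon=1+\frac1{2\log L}+\cdots\,.
\end{equation}
Corrections of this type have been studied numerically, see e.g.~\cite{dQ1,dQ2}.

Rigorous results are more recent. Mahfouf~\cite{Mah} and Av\'erous and Mahfouf~\cite{AM} treat disorder whose strength vanishes with the mesh. For fixed and sufficiently weak bounded disorder, quenched convergence of interfaces to~$\mathrm{SLE}_3$ is obtained in the preprint~\cite{OAI1}. For weak two-valued disorder, and conditionally on certain deterministic estimates, the preprint~\cite{OAI2} shows that the relative second moment of the spin correlation grows as~$(\log r)^{1/4+o(1)}$. To our knowledge, none of the three statements in~\eqref{eq:pred} has been proved for any non-degenerate i.i.d.\ law. The goal of this article is to prove all three for an explicit family of laws.

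\subsection{Results}

For~$\lambda\in(0,1)$, consider the probability measure
\[
\mu_\lambda(dt)=\frac{2}{B\big(\frac\lambda2,\frac{1-\lambda}2\big)}\,(\sinh t)^{\lambda-1}\,dt\qquad\text{on }(0,\infty)\,.
\]
The Kramers--Wannier involution~$t\mapsto t^*$, defined by~$\sinh t\,\sinh t^*=1$, exchanges~$\mu_\lambda$ and~$\mu_{1-\lambda}$. Give the edges of~$(\Z/L\Z)\times\Z$ independent couplings~$J_e$, with~$2J_e$ of law~$\mu_\lambda$ if~$e$ is horizontal and of law~$\mu_{1-\lambda}$ if~$e$ is vertical. A spin configuration has weight~$\exp(\sum_{e=uv}J_e\sigma_u\sigma_v)$. The model is self-dual in law, and its couplings are i.i.d.\ for~$\lambda=\frac12$.

Let~$Z_{L,n}$ and~$\langle\cdot\rangle_{L,n}$ denote the partition function and the Gibbs state on~$(\Z/L\Z)\times\{1,\dots,n\}$, with free boundary conditions. The limits
\[
f_L=\lim_{n\to\infty}\frac{\log Z_{L,n}}{Ln}\qquad\text{and}\qquad\frac1{\xi_\sigma}=-\lim_{n\to\infty}\frac1n\log\langle\sigma_{(0,1)}\sigma_{(0,n)}\rangle_{L,n}
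\]
exist almost surely and are deterministic. The first one does not change if the two ends are glued to form a torus or a Klein bottle. As usual, the inverse correlation length~$1/\xi_\varepsilon$ of the energy is defined as the gap between the two largest Lyapunov exponents of the transfer matrices, restricted to the sector which is even under the global spin flip.

\begin{theorem}\label{thm:main}
Fix~$\lambda\in(0,1)$ and set~$v=\tan(\pi\lambda/2)$. As~$L\to\infty$, we have
\begin{align*}
f_L&=f_\infty+\frac{\pi v}{6L^2}\Big(\frac12+o\Big(\frac1{\log L}\Big)\Big)\,,\\
\frac1{\xi_\sigma}&=\frac{2\pi v}{L}\Big(\frac18+\frac1{16\log L}+o\Big(\frac1{\log L}\Big)\Big)\,,\\
\frac1{\xi_\varepsilon}&=\frac{2\pi v}{L}\Big(1+\frac1{2\log L}+o\Big(\frac1{\log L}\Big)\Big)\,.
\end{align*}
\end{theorem}

The constant~$f_\infty$ is given in~\eqref{eq:finfty} below. Although the laws of the couplings depend strongly on~$\lambda$, the corrections only do so through the factor~$v$. The terms of order~$1/\log L$ are absent from the pure model, and are entirely due to the disorder.

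Theorem~\ref{thm:main} comes from an identity which is valid for every circumference. To state it, fix~$L\ge2$ and~$1\le k\le L$, set~$N=2L$, and extend vectors~$x\in\R^N$ by~$x_{j+N}=(-1)^{k-1}x_j$. The~\emph{$j$-th boost} with parameter~$t$ is the linear map
\begin{equation}\label{eq:boost}
(x_j,x_{j+1})\longmapsto(x_j\cosh t+x_{j+1}\sinh t,\;x_j\sinh t+x_{j+1}\cosh t)
\end{equation}
which fixes the other coordinates. A \emph{layer} consists of the boosts with~$j\in\Z/N\Z$ odd followed by those with~$j$ even, all parameters being independent of law~$\mu_\lambda$. Let~$\Gamma_k$ be the sum of the~$k$ largest Lyapunov exponents of a product of independent layers, and set~$\Gamma_0=0$. We will see in Lemma~\ref{lem:spin} that
\begin{equation}\label{eq:dict}
f_L=\tfrac12\E\log(2\sinh 2J_{\rm vert})+\frac{\Gamma_L}{2L}\,,\qquad\frac1{\xi_\sigma}=\frac{\Gamma_L-\Gamma_{L-1}}2\,,\qquad\frac1{\xi_\varepsilon}=\Gamma_L-\Gamma_{L-2}\,.
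\end{equation}

\begin{theorem}\label{thm:exact}
Set~$w_\lambda(x)=\big|\Gamma\big(\frac{1+\lambda}4+\frac{ix}2\big)\,\Gamma\big(\frac{1-\lambda}4+\frac{ix}2\big)\big|^2$. For all~$L\ge2$ and~$1\le k\le L$, we have
\[
\Gamma_k=\frac2L\,\frac{d}{d\lambda}\log\int_{\R^k}\prod_{a<b}(x_a-x_b)\sinh\pi(x_a-x_b)\,\prod_{a=1}^kw_\lambda(x_a)^L\,dx\,.
\]
\end{theorem}

To prove this formula, we construct a stationary measure for the action of the layers on isotropic~$k$-planes. The growth rate~$\Gamma_k$ turns out to be the logarithmic derivative of the mass of this measure, which we compute with spherical functions. The idea of choosing the disorder so that stationary measures become explicit comes from integrable polymers~\cite{Sep,BLD,BCY}, and was applied to dimers in~\cite{DVP}. The integral operators of Section~\ref{sec:mass} are those of the Calogero--Sutherland system~\cite{HR,Hal,KK,BCDK}.

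We then view the integral as a gas of particles on the line. For~$k=L-m$ with~$m$ fixed, this gas fills an interval of length about~$\frac2\pi\log L$. We study it with loop equations, in the spirit of~\cite{Joh}. The central charge comes from the variance of a single linear statistic. The logarithmic corrections come from the~$m$ missing particles, whose charge is pushed to the two ends of the interval.

\subsection{Further directions}

\subsubsection*{Other laws}
The predictions~\eqref{eq:pred} should hold at criticality for every reasonable law of the couplings. Our proof depends on the specific form of~$\mu_\lambda$, and says nothing about other laws.

\subsubsection*{Finite aspect ratio}
We let the length of the cylinder tend to infinity before its circumference. It remains to be shown that the theta function formulas of~\cite{FF,Cim} hold for disordered tori and Klein bottles of bounded aspect ratio.

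\subsubsection*{The next order}
Our result shows that the effective central charge has no correction of order~$1/\log L$. Its first correction is expected~\cite{LC} to be of order~$(\log L)^{-3}$. Extracting it from Theorem~\ref{thm:exact} would require a finer study of the ends of the gas.

\subsection*{Organisation of the article}
Section~\ref{sec:stat} relates the Ising model to boosts and constructs the stationary measure. Its mass is computed in Section~\ref{sec:mass}, which completes the proof of Theorem~\ref{thm:exact}. Section~\ref{sec:as} contains the asymptotic analysis and the proof of Theorem~\ref{thm:main}.

\section{Transfer matrices and stationary measures}\label{sec:stat}

In Section~\ref{sub:spin}, we prove~\eqref{eq:dict}. In Section~\ref{sub:setup}, we lift the boosts to a space of closed chains of symmetric matrices, and single out an invariant domain in this space. We give coordinates on this domain in Section~\ref{sub:coord}, and the stationary measure in Section~\ref{sub:stat}. Throughout Sections~\ref{sec:stat} and~\ref{sec:mass}, the letter~$C$ denotes positive constants which only depend on the dimensions involved.

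\subsection{From spins to boosts}\label{sub:spin}

On~$(\C^2)^{\otimes L}$, set~$h_{2i-1}=\sigma^x_i$ and~$h_{2i}=\sigma^z_i\sigma^z_{i+1}$. After removing a factor~$(2\sinh 2J_e)^{1/2}$ for each vertical edge, the transfer matrix of a row reads
\[
T=\prod_{j\text{ even}}e^{t_jh_j/2}\prod_{j\text{ odd}}e^{t_jh_j/2}\,,
\]
where~$t_j=2J_e$ for horizontal edges and~$t_j=(2J_e)^*$ for vertical ones. The~$t_j$ are therefore i.i.d.\ of law~$\mu_\lambda$.

The matrix~$T$ preserves the even and odd sectors, i.e.\ the eigenspaces of~$\prod_i\sigma_i^x$. In the eigenbasis of the~$\sigma_i^x$, it has positive entries within each sector, and their logarithms are integrable. Hence, every entry of a long product grows at the top Lyapunov exponent of its sector. We denote these two exponents by~$\Lambda_{\rm even}$ and~$\Lambda_{\rm odd}$. This proves the existence of~$f_L$ and~$\xi_\sigma$, with
\[
f_L=\tfrac12\E\log(2\sinh2J_{\rm vert})+\Lambda_{\rm even}/L\qquad\text{and}\qquad1/\xi_\sigma=\Lambda_{\rm even}-\Lambda_{\rm odd}\,.
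\]

\begin{lemma}\label{lem:spin}
The equalities~\eqref{eq:dict} hold.
\end{lemma}

\begin{proof}
We use Kaufman's spinor representation~\cite{Kau}. Set~$T^+=T$, and let~$T^-$ be obtained from~$T$ by changing the sign of~$h_N$. The matrices
\[
\gamma_{2i-1}=\sigma_1^x\cdots\sigma_{i-1}^x\sigma_i^z\qquad\text{and}\qquad\gamma_{2i}=\gamma_{2i-1}\sigma_i^x
\]
anticommute, and satisfy~$\gamma_j^2=(-1)^{j-1}$. We have~$h_j=\gamma_j\gamma_{j+1}$ for~$j<N$, and~$h_N=\mp\gamma_N\gamma_1$ on the even and odd sectors, respectively. The commutator with~$\frac12\gamma_j\gamma_{j+1}$ exchanges~$\gamma_j$ and~$\gamma_{j+1}$ up to the sign~$(-1)^j$. These signs can be absorbed in the~$\gamma_j$, at the cost of a factor~$(-1)^L$ around the cycle.

Consequently, for~$s=\pm$, a product of matrices~$T^s$ on the even sector and the corresponding product of~$T^{-s}$ on the odd sector are the two half-spin representations of one element of~$\mathrm{Spin}(L,L)$. Its vector representation is the product of layers with boundary condition~$x_{j+N}=s(-1)^{L-1}x_j$. Let~$e^{\pm a_i}$ be the singular values of the latter, with~$a_1\ge\dots\ge a_L\ge0$. Those of the half-spin representations are then~$\exp\frac12(\pm a_1\pm\dots\pm a_L)$, sorted according to the parity of the number of minus signs.

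Take~$s=+$. Entrywise domination in the~$\sigma^x$ basis, followed by the Perron--Frobenius theorem in the~$\sigma^z$ basis, shows that the even sector has the larger norm. Its two largest singular values are thus~$\exp\frac12\sum_ia_i$ and~$\exp(\frac12\sum_ia_i-a_{L-1}-a_L)$. This gives the first and third equalities.

Take~$s=-$. The product of the two norms is~$\exp(a_1+\dots+a_{L-1})$, so it is enough to check that~$T^+$ on the odd sector and~$T^-$ on the even one have the same top exponent. In both cases, the~$h_j$ are symmetric involutions which anticommute with their neighbours and commute otherwise. The pair~$(\prod_{j\text{ odd}}h_j,\prod_{j\text{ even}}h_j)$ equals~$(-1,1)$ in the first case and~$(1,-1)$ in the second. These relations define a full matrix algebra of size~$2^{L-1}$. The two representations are therefore equivalent after the shift~$j\mapsto j+1$, which does not affect the Lyapunov exponent.
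\end{proof}

\subsection{The general setup}\label{sub:setup}

Fix~$1\le k\le L$ and set~$\epsilon_j=(-1)^{j+k-1}$. A \emph{chain} is a pair~$(H_0,X)$, where~$H_0$ is a real symmetric~$k\times k$ matrix and~$X=(X_1,\dots,X_N)$ is a real~$k\times N$ matrix of rank~$k$ such that~$\sum_{j=1}^N\epsilon_jX_jX_j^T=0$. Thus, the rows of~$X$ span an isotropic~$k$-plane for the form~$\sum_j\epsilon_jx_j^2$. We set
\[
X_{j+N}=(-1)^{k-1}X_j\qquad\text{and}\qquad H_j=H_{j-1}+\epsilon_jX_jX_j^T\,,
\]
so that the sequence~$(H_j)$ is~$N$-periodic. The \emph{reversal}~$X_j\mapsto X_{N+1-j}$,~$H_j\mapsto H_{N-j}$ maps chains to chains.

The group~$\mathrm{GL}_k(\R)$ acts freely and properly by~$(H_0,X)\mapsto(gH_0g^T,gX)$. Let~$\M$ be the quotient of the set of chains whose matrices~$H_j$ are all invertible. The measure
\[
\prod_{j=1}^N|\det H_j|^{-1/2}\,dH_0\;\delta\Big(\sum_{j=1}^N\epsilon_jX_jX_j^T\Big)\,dX
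\]
is~$\mathrm{GL}_k(\R)$-invariant. We denote by~$\mathfrak m$ its quotient by Haar measure, which is a measure on~$\M$.

The~\emph{$j$-th flow} applies the boost~\eqref{eq:boost} to~$(X_j,X_{j+1})$ and fixes~$H_i$ for all~$i\not\equiv j\pmod N$. It commutes with~$\mathrm{GL}_k(\R)$ and preserves~$dH_0\,\delta(\cdots)\,dX$. We write~$\partial_j$ for the derivative along this flow, so that
\[
\partial_jH_j=\epsilon_j(X_jX_{j+1}^T+X_{j+1}X_j^T)\,.
\]

\begin{lemma}\label{lem:abc}
For a fixed symmetric matrix~$G$, we have~$\det(H_j(t)-G)=ae^{2t}+b+ce^{-2t}$ along the~$j$-th flow, with
\[
b^2-4ac=\det(H_{j-1}-G)\det(H_{j+1}-G)\qquad\text{and}\qquad c=\epsilon_jV^T\mathrm{adj}(H_{j-1}-G)V\,,
\]
where~$V=\frac12(X_j-X_{j+1})$.
\end{lemma}

\begin{proof}
With~$U=\frac12(X_j+X_{j+1})$, we have
\[
H_j(t)=H_{j-1}+\epsilon_j(e^tU+e^{-t}V)(e^tU+e^{-t}V)^T\,,\qquad H_{j+1}=H_{j-1}+2\epsilon_j(UV^T+VU^T)\,.
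\]
The claim follows from the determinant formulas for perturbations of rank one and two.
\end{proof}

For~$0\le j\le N$, the rank of~$H_j-H_0$ is at most~$d_j=\min(j,N-j,k)$. We can therefore write
\[
P_j(z):=\det(z-H_0^{-1}H_j)=(z-1)^{k-d_j}p_j(z)\,,
\]
with~$p_j$ monic of degree~$d_j$. Note that~$e_j:=2d_j-d_{j-1}-d_{j+1}$ equals~$\mathbf 1_{j=k}+\mathbf 1_{j=N-k}$, and that~$\epsilon_k=\epsilon_{N-k}=-1$.

\begin{definition}
Let~$\D\subset\M$ be the set of chains such that, for every~$0<j<N$,
\begin{enumerate}[(a)]
\item the roots of~$p_j$ are real, simple, and of sign~$\epsilon_j$;
\item each of these roots~$z$ satisfies~$\partial_j|z|>0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:closed}
The set~$\D$ is open and closed in~$\M$.
\end{lemma}

\begin{proof}
It is clearly open. Apply Lemma~\ref{lem:abc} with~$G=zH_0$, and divide by the common power of~$z-1$. At every root~$z$ of~$p_j$, we obtain
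\begin{equation}\label{eq:speed}
(\partial_jp_j)(z)^2=4(z-1)^{e_j}p_{j-1}(z)p_{j+1}(z)\,.
\end{equation}
Consider a sequence in~$\D$ which converges in~$\M$. The limits of the roots of~$p_j$ are non-zero, hence of sign~$\epsilon_j$. The right-hand side of~\eqref{eq:speed} therefore stays away from zero. By~(b), the polynomial~$\partial_jp_j$ takes opposite signs at consecutive roots of~$p_j$. Since this polynomial converges, two roots cannot collide. So~(a) holds in the limit, and so does~(b), by~\eqref{eq:speed}.
\end{proof}

\begin{lemma}\label{lem:orbit}
For every~$j\in\Z/N\Z$, almost every orbit of the~$j$-th flow which meets~$\D$ does so in a half-line~$(t_*,\infty)$, where~$t_*$ is finite and~$\det H_j(t_*)=0$.
\end{lemma}

\begin{proof}
We claim that~$\partial_j|\det H_j|\ge0$ on~$\D$. Assume this for now. By Lemma~\ref{lem:closed}, an orbit can only enter or leave~$\D$ when~$\det H_j$ vanishes, so it never leaves~$\D$. If it stays in~$\D$ as~$t\to-\infty$, then~$\det H_j(t)$ remains bounded, and so~$c=0$ in Lemma~\ref{lem:abc} with~$G=0$. This happens on a null set: the condition~$X_j=X_{j+1}$ defines a proper analytic subset of each component of the isotropic Grassmannian, and~$c$ is otherwise a non-zero polynomial in~$H_0$.

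For~$0<j<N$, the claim follows from~(b). For~$j=0$, we have~$\partial_0\log|\det H_0|=2X_1^TH_0^{-1}X_N$. Since~$p_k$ and~$p_{N-k}$ have negative roots, the matrices~$H_k-H_0$ and~$H_{N-k}-H_0$ are invertible. Both~$X_1,\dots,X_k$ and~$X_{N-k+1},\dots,X_N$ are thus bases of~$\R^k$. By continuity, we may perturb~$H_0$ and assume that~$p_j(1)\ne0$ whenever~$d_j<k$.

Call~$f$ an eigenvector \emph{of level~$j$} if~$H_jf=zH_0f$ for a root~$z$ of~$p_j$. These eigenvectors form an~$H_0$-orthogonal basis of a space~$E_j$. This space is spanned by the~$H_0^{-1}X_i$ with~$i\le j$ if~$j\le N-k$, and by those with~$i>j$ if~$j\ge N-k$. We show by decreasing induction on~$j$ that
\begin{equation}\label{eq:pos}
\frac{(f\cdot X_j)(f\cdot X_l)}{f^TH_0f}>0\qquad\text{for~$f$ of level~$j$ and~$j<l\le N$.}
\end{equation}
For~$l=j+1$, this is condition~(b). Let~$l>j+1$. If~$f'$ has level~$j+1$ and eigenvalue~$z'$, then computing~$f^TH_{j+1}f'$ in two ways gives
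\[
(|z|+|z'|)\,f^TH_0f'=(f\cdot X_{j+1})(f'\cdot X_{j+1})\,.
\]
One of the vectors~$f$ and~$H_0^{-1}X_l$ lies in~$E_{j+1}$. Expanding it in the eigenbasis, we get
\[
f\cdot X_l=(f\cdot X_{j+1})\sum_{f'}\frac{(f'\cdot X_{j+1})(f'\cdot X_l)}{(|z|+|z'|)\,f'^TH_0f'}\,.
\]
The sum is positive by induction, which proves~\eqref{eq:pos}. Taking~$j=1$,~$f=H_0^{-1}X_1$ and~$l=N$ yields~$X_1^TH_0^{-1}X_N>0$.
\end{proof}

\subsection{Coordinates}\label{sub:coord}

For a chain in~$\D$, let~$y^j=(y^j_1<\dots<y^j_{d_j})$ be the moduli of the roots of~$p_j$. We use the notations
\[
\Delta(y)=\prod_{a<b}|y_a-y_b|\qquad\text{and}\qquad\Pi(y,y')=\prod_{a,b}(y_a+y_b')^{-1/2}\,.
\]
The next computation is an indefinite analogue of the classical one for the eigenvalues of the corners of a symmetric matrix, see e.g.~\cite{Ner}.

\begin{proposition}\label{prop:coord}
The map~$\D\to\prod_{j=1}^{N-1}\{0<y^j_1<\dots<y^j_{d_j}\}$ is a diffeomorphism. It sends~$\mathfrak m$ to
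\begin{equation}\label{eq:density}
C\,\Pi(y^k,1)\,\Pi(y^{N-k},1)\prod_{j=1}^{N-2}\Pi(y^j,y^{j+1})\prod_{j=1}^{N-1}\Big(\Delta(y^j)\prod_a(y_a^j)^{-1/2}dy^j\Big)\,.
\end{equation}
If~$k=L$, then~$\det(X_1,\dots,X_k)=\det(X_{k+1},\dots,X_N)$ on~$\D$.
\end{proposition}

\begin{proof}
We fix the gauge~$(X_1,\dots,X_k)=I$, and reconstruct the chain from the roots in three steps. At level~$j$, we write~$z_a$ for the roots of~$p_j$ and~$\dot p_j$ for its derivative.

\emph{The first~$k$ levels.} Set~$B=H_0^{-1}$, let~$B_j$ be its upper left~$j\times j$ corner, and let~$\sE_j=\mathrm{diag}(\epsilon_1,\dots,\epsilon_j)$. Then~$p_j$ is the characteristic polynomial of~$1+\sE_jB_j$. Suppose that~$B_j$ is known, with~$j<k$. Choose eigenvectors~$q_a$ of~$1+\sE_jB_j$ such that~$\eta_a:=q_a^T\sE_jq_a=\pm1$, and let~$r_a$ be the last coordinate of~$q_a$. Write~$(b,\beta)$ for the last column of~$B_{j+1}$, and set~$v_a=q_a\cdot b$. By Cramer's rule and the Schur complement formula,
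\[
\frac{p_{j-1}(z)}{p_j(z)}=\sum_a\frac{\epsilon_j\eta_ar_a^2}{z-z_a}\,,\qquad\frac{p_{j+1}(z)}{p_j(z)}=z-1+\epsilon_j\beta+\sum_a\frac{\epsilon_j\eta_av_a^2}{z-z_a}\,.
\]
If~$p_{j+1}$ satisfies~(a), then~$p_{j-1}(z_a)p_{j+1}(z_a)>0$. Any such~$p_{j+1}$ therefore determines~$\beta$ and positive values of the~$v_a^2$. As~$\partial_jz_a=2\eta_ar_av_a$, condition~(b) at level~$j$ selects the sign of each~$v_a$.

The map from~$(v_a^2,\beta)$ to the coefficients of~$p_{j+1}$ is affine, with Jacobian~$\Delta(y^j)$. Moreover, we have~$\prod_a|v_a|=\Pi(y^j,y^{j+1})^{-1}\Delta(y^j)^{-1}$. It follows that
\begin{equation}\label{eq:step}
db\,d\beta=dv\,d\beta=C\,\Pi(y^j,y^{j+1})\,\Delta(y^{j+1})\,dy^{j+1}\,.
\end{equation}
Let~$\mathcal T$ be the set of matrices~$B$ satisfying~(a) for~$j\le k$ and~(b) for~$j<k$. We have shown that~$\mathcal T$ is parametrized by~$y^1,\dots,y^k$, with
\begin{equation}\label{eq:dB}
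dB=C\,\Delta(y^k)\,dy^k\prod_{j<k}\Pi(y^j,y^{j+1})\,\Delta(y^j)\,dy^j\,.
\end{equation}
Note also that~$dH_0=|\det H_0|^{k+1}dB$, and that~$|\det H_0|^{1/2}=\Pi(y^k,1)$.

\emph{The middle levels.} For~$k\le j\le N-k$, choose eigenvectors~$f_a$ of level~$j$ such that~$\eta_a:=f_a^TH_0f_a=\pm1$. We have
\[
\frac{P_{j-1}(z)}{p_j(z)}=1+\sum_a\frac{\epsilon_j\eta_a(f_a\cdot X_j)^2}{z-z_a}\,,\qquad\frac{P_{j+1}(z)}{p_j(z)}=1+\sum_a\frac{\epsilon_j\eta_a(f_a\cdot X_{j+1})^2}{z-z_a}\,.
\]
Under~(a), both~$P_{j-1}(z_a)$ and~$P_{j+1}(z_a)$ have sign~$\epsilon_j^k$. The first identity gives
\begin{equation}\label{eq:eta}
\eta_a=\epsilon_j^{k+1}\sgn\dot p_j(z_a)\,.
\end{equation}
For~$j<N-k$, the second identity and condition~(b) then determine~$X_{j+1}$ from an arbitrary~$y^{j+1}$. As in~\eqref{eq:step}, we find
\[
dX_{j+1}=C\,|\det H_0|^{1/2}\,\Pi(y^j,y^{j+1})\,\Delta(y^{j+1})\,dy^{j+1}\,.
\]

\emph{The last~$k$ levels.} Set~$X'=(X_N,\dots,X_{N-k+1})$ and~$B'=X'^TH_0^{-1}X'$. The chain closes up if and only if~$X'\sE_kX'^T=H_{N-k}-H_0$. By reversal, the conditions at the levels~$j>N-k$ say that~$B'$ is the element of~$\mathcal T$ with coordinates~$y^{N-1},\dots,y^{N-k}$.

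Given~$B'$, the matrix~$X'$ must be a congruence from the pair of forms~$(B'^{-1},B'^{-1}+\sE_k)$ to the pair~$(H_0,H_{N-k})$. These pairs have the same simple eigenvalues and, by~\eqref{eq:eta}, the same signs~$\eta_a$. There are thus~$2^k$ such congruences, which differ by the signs of the eigenvectors. Exactly one of them satisfies~(b) at level~$N-k$. This proves the first assertion.

The solutions~$X'$ of the closing condition form a coset of the orthogonal group of~$\sE_k$. On this coset, the measure~$\delta(\cdots)\,dX'$ is Haar measure multiplied by
\[
C\,|\det(H_{N-k}-H_0)|^{-1/2}=C\,|\det H_0|^{-1/2}\,\Pi(y^{N-k},1)\,.
\]
By the Weyl integration formula,~$dB'$ is~$C\Delta(y^{N-k})\,dy^{N-k}$ times the same Haar measure. The latter is therefore given by~\eqref{eq:dB} for~$B'$, with the factor~$\Delta(y^{N-k})\,dy^{N-k}$ removed. Finally, we have~$\prod_j|\det H_j|^{-1/2}=|\det H_0|^{-N/2}\prod_{j,a}(y^j_a)^{-1/2}$. The total power of~$|\det H_0|$ is
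\[
-\tfrac N2+(k+1)+\tfrac{N-2k}2-\tfrac12=\tfrac12\,,
\]
which proves~\eqref{eq:density}.

If~$k=L$, the closing condition forces~$\det X'=\pm1$. Since~$\D$ is connected, we can find this sign at a point where~$y^{N-j}=y^j$ for all~$j$. There,~$X'$ preserves the pair~$(H_0,H_k)$, and~(b) shows that~$X'^Tf_a=\eta_af_a$. By~\eqref{eq:eta}, we get~$\det X'=(-1)^{k(k-1)/2}$. Reversing the order of the columns gives the last assertion.
\end{proof}

\subsection{The stationary measure}\label{sub:stat}

Define
\[
S=\sum_{j=1}^N(-1)^j\log|\det H_j|\qquad\text{and}\qquad\mathcal Z(\lambda)=\int_\D e^{\lambda S/2}\,d\mathfrak m\,.
\]
We will see in Proposition~\ref{prop:mass} that~$\mathcal Z$ is finite and even on~$(-1,1)$. In particular,~$S$ has exponential moments for the probability measures~$\nu_\pm=\mathcal Z(\lambda)^{-1}e^{\pm\lambda S/2}\,\mathfrak m|_\D$. The form of~$\mu_\lambda$ is used in the following lemma, which rests on a one-dimensional star-triangle identity.

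\begin{lemma}\label{lem:stat}
Running the odd flows for independent times of law~$\mu_\lambda$ sends~$\nu_+$ to~$\nu_-$. In the same way, the even flows send~$\nu_-$ to~$\nu_+$.
\end{lemma}

\begin{proof}
Consider an orbit of the~$j$-th flow as in Lemma~\ref{lem:orbit}, parametrized so that~$t_*=0$. By Lemma~\ref{lem:abc}, the function~$D(t)=|\det H_j(t)|$ is given for~$t>0$ by
\[
D(t)=\sinh t\,(\alpha\cosh t+\beta\sinh t)\,,\qquad\text{with}\qquad\alpha=2\,|\det H_{j-1}\det H_{j+1}|^{1/2}\,.
\]
The substitution~$r=\coth t$ turns the following integral into a beta integral:
\[
\int_0^T\sinh(T-t)^{\lambda-1}D(t)^{-\frac{1+\lambda}2}\,dt=B\big(\lambda,\tfrac{1-\lambda}2\big)\,\alpha^{-\lambda}\,D(T)^{-\frac{1-\lambda}2}\,.
\]
By the duplication formula,~$2^{-\lambda}B(\lambda,\frac{1-\lambda}2)=\frac12B(\frac\lambda2,\frac{1-\lambda}2)$, which is the normalizing constant of~$\mu_\lambda$.

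Now, consider a measure with density~$\mathbf 1_\D\prod_i|\det H_i|^{\theta_i}$ with respect to~$dH_0\,\delta(\cdots)\,dX$, where~$\theta_j=-\frac{1+\lambda}2$ and~$\sum_i\theta_i=-\frac N2$. The above identity shows that running the~$j$-th flow for a time of law~$\mu_\lambda$ raises~$\theta_j$ by~$\lambda$ and lowers each of~$\theta_{j\pm1}$ by~$\frac\lambda2$. For~$\nu_+$, we have~$\theta_i=-\frac12+(-1)^i\frac\lambda2$. Applying this rule to all odd~$j$ produces~$\nu_-$. The even case is identical.
\end{proof}

\begin{proposition}\label{prop:growth}
We have~$\Gamma_k=\frac2L(\log\mathcal Z)'(\lambda)$.
\end{proposition}

\begin{proof}
Start from a chain of law~$\nu_+$ and apply independent layers. By Lemma~\ref{lem:stat}, the resulting process in~$\M$ is stationary. The quantity~$\Sigma=\sum_{j=1}^N\log|\det H_j|$ changes by the increment of~$-S$ during the odd half of a layer, and by that of~$S$ during the even half. Its increments are therefore stationary and integrable, with mean
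\[
2\nu_+(S)-2\nu_-(S)=8(\log\mathcal Z)'(\lambda)
\]
per layer. Furthermore,~$\Sigma-N\log\det(XX^T)$ is a function on~$\M$, so its law does not change with time. By the ergodic theorem, it remains to show that the wedge product of the rows of~$X$, whose squared norm is~$\det(XX^T)$, almost surely grows at the top rate~$\Gamma_k$. Indeed, this gives~$2N\Gamma_k=8(\log\mathcal Z)'(\lambda)$.

Because of the sign~$(-1)^{k-1}$, each boost acts on~$\bigwedge^k\R^N$ by a non-negative matrix, and sufficiently many layers act by a positive one. Hence, the subspace of vectors which grow more slowly than~$\Gamma_k$ contains no vector with positive coordinates. There exists an isotropic plane with positive Pl\"ucker coordinates: in terms of the standard basis~$(\mathbf e_j)$, apply sufficiently many layers to the span of~$\mathbf e_1+\mathbf e_2,\dots,\mathbf e_{2k-1}+\mathbf e_{2k}$. By analyticity, the slow planes form a null set in the component of the isotropic Grassmannian which contains it.

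The row space of~$X$ has an absolutely continuous law and is independent of the layers, so we only need to know that it lies in this component. For~$k<L$, the isotropic Grassmannian is connected. For~$k=L$, it has two components, on which~$\det(X_1,\dots,X_k)=\pm\det(X_{k+1},\dots,X_N)$, respectively. We conclude by the last assertion of Proposition~\ref{prop:coord}.
\end{proof}

\section{Computing the total mass}\label{sec:mass}

In this section, we transform the integral of~\eqref{eq:density} into that of Theorem~\ref{thm:exact}. The operators and eigenvalue equations below are the case of coupling~$\frac12$ of those in~\cite{HR,Hal,BCDK}. In this case, they follow from Gaussian integrals, so we include the proofs.

\subsection{Spherical functions}

Let~$\mathcal P_d$ be the cone of positive definite~$d\times d$ matrices, with its invariant measure~$d^*Y=(\det Y)^{-(d+1)/2}dY$. Write~$Y=R^TR$, where~$R$ is upper triangular with positive diagonal entries~$r_a(Y)$. For~$\nu\in\C^d$, the spherical function is
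\[
\varphi_\nu(Y)=\int_{\mathrm O(d)}\prod_{a=1}^dr_a(O^TYO)^{\nu_a+a-\frac{d+1}2}\,dO\,.
\]
Clearly,~$|\varphi_\nu|\le\varphi_{\re\nu}$ and~$(\det Y)^{u/2}\varphi_\nu=\varphi_{\nu+(u,\dots,u)}$. We use the following standard facts, see~\cite[Chapters~VII and~XIV]{FK}.
\begin{enumerate}[(i)]
\item We have~$\varphi_\nu(Y^{-1})=\varphi_{-\nu}(Y)$.
\item For~$A\in\mathcal P_d$ and~$\re\nu_a+s>\frac{d-1}2$,
\[
\int e^{-\tr AY}\varphi_\nu(Y)(\det Y)^{s/2}d^*Y=C\prod_a\Gamma\Big(\frac{\nu_a+s}2-\frac{d-1}4\Big)\,\varphi_{-\nu}(A)(\det A)^{-s/2}\,.
\]
\item The transform~$\hat f(x)=\int f\varphi_{-ix}\,d^*Y$ extends to an isometry from the~$\mathrm O(d)$-invariant functions of~$L^2(d^*Y)$ to~$L^2(\R^d,\varpi)$, where~$\varpi=C\prod_{a<b}(x_a-x_b)\tanh\frac\pi2(x_a-x_b)\,dx$. The inversion formula holds for smooth compactly supported functions.
\end{enumerate}
Suppose that~$f$ is invariant, that~$\int|f|\varphi_0\,d^*Y<\infty$, and that~$\hat f\in L^2(\varpi)$. Pairing~$f$ with test functions and using the inversion formula shows that~$f\in L^2$, with transform~$\hat f$.

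For~$Y\in\mathcal P_n$ and~$Y'\in\mathcal P_d$ with eigenvalues~$y$ and~$y'$, set
\[
\K(Y,Y')=(\det Y)^{d/4}(\det Y')^{n/4}\,\Pi(y,y')\,,\qquad\Omega(Y)=\K(Y,1)\,,
\]
where~$1\in\mathcal P_1$. We define operators from functions on~$\mathcal P_d$ to functions on~$\mathcal P_n$ by
\[
(\Q_uf)(Y)=\int\K(Y,Y')\Big(\frac{\det Y}{\det Y'}\Big)^{u/2}f(Y')\,d^*Y'\,,
\]
and we set~$\mathsf c(s)=\Gamma(\frac14+\frac s2)\Gamma(\frac14-\frac s2)$.

\begin{lemma}\label{lem:Q}
If~$n=d$ and~$|\re(\nu_a-u)|<\frac12$ for all~$a$, then~$\Q_u\varphi_\nu=C\prod_a\mathsf c(\nu_a-u)\,\varphi_\nu$.
If~$n=d+1$ and~$|\re(\nu_a-u)|<1$ for all~$a$, then~$\Q_u\varphi_\nu=C\,\varphi_{(\nu,u)}/\prod_a\cos\frac\pi2(\nu_a-u)$.
\end{lemma}

\begin{proof}
We may assume that~$u=0$. For real~$\nu$, all the integrands below are positive, and the complex case follows by domination. Set~$\theta=\frac12(n-d+1)$. We have
\[
\Pi(y,y')=C\int\exp(-\tr G^TYG-\tr G^TGY')\,dG\,,
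\]
where~$G$ runs over real~$n\times d$ matrices. By~(ii), integrating over~$Y'$ gives
\[
C\prod_a\Gamma\Big(\frac{\theta+\nu_a}2\Big)(\det Y)^{d/4}\int e^{-\tr G^TYG}\varphi_{-\nu}(G^TG)(\det G^TG)^{-n/4}\,dG\,.
\]
By invariance under~$G\mapsto GO$, we may drop the average over~$\mathrm O(d)$ in the definition of~$\varphi_{-\nu}$. Write~$G=O\binom T0$, with~$O\in\mathrm O(n)$ and~$T$ upper triangular with diagonal entries~$t_a>0$, so that~$dG=C\prod_at_a^{n-a}\,dT\,dO$. The last integral becomes
\[
C\iint e^{-\|RT\|^2}\prod_at_a^{\theta-1-\nu_a}\,dT\,dO\,,
\]
where~$R$ is the~$d\times d$ corner of the triangular factor of~$O^TYO$. The substitution~$T\mapsto RT$ has Jacobian~$\prod_ar_a^{d+1-a}$. It produces the factor~$\prod_a\Gamma(\frac{\theta-\nu_a}2)$ and a product of powers of the~$r_a$. Together with~$(\det Y)^{d/4}$, these powers are~$r_a^{\nu_a+a-(n+1)/2}$ for~$1\le a\le n$, where~$\nu_n=0$ if~$n=d+1$. This is the claim.
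\end{proof}

Let~$F_u=\Q_{u_k}\cdots\Q_{u_1}1$, where~$\mathcal P_0$ is a point and the dimension increases by one at each step. By Lemma~\ref{lem:Q}, we have
\begin{equation}\label{eq:F}
F_u=C\,\varphi_u\Big/\prod_{a<b}\cos\tfrac\pi2(u_a-u_b)\,.
\end{equation}

\begin{lemma}\label{lem:cauchy}
If~$u,\nu\in\C^k$ satisfy~$|\re(u_a-\nu_b)|<\frac12$ for all~$a,b$, then
\[
\int F_u\,F_{-\nu}\,\Omega\,d^*Y=C\prod_{a,b}\mathsf c(u_a-\nu_b)\,.
\]
\end{lemma}

\begin{proof}
Let~$u'$ and~$\nu'$ be obtained by removing the last coordinates. Expand~$F_u=\Q_{u_k}F_{u'}$, and note that~$\K(Y,Y')\,\Omega(Y)=\K(Y,Y'\oplus1)$. By Lemma~\ref{lem:Q}, integration over~$Y$ gives
\[
C\prod_{b\le k}\mathsf c(u_k-\nu_b)\int_{\mathcal P_{k-1}}F_{u'}(Y')\,F_{-\nu}(Y'\oplus1)\,d^*Y'\,.
\]
Next, expand~$F_{-\nu}=\Q_{-\nu_k}F_{-\nu'}$ and use~$\K(Y'\oplus1,Y'')=\K(Y',Y'')\,\Omega(Y'')$. Integration over~$Y'$ gives~$C\prod_{a<k}\mathsf c(u_a-\nu_k)$ times the integral of the statement for~$(u',\nu')$. We conclude by induction.
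\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}

In view of Proposition~\ref{prop:growth}, the theorem is a consequence of the following statement.

\begin{proposition}\label{prop:mass}
For~$|\lambda|<1$, we have
\[
\mathcal Z(\lambda)=C\int_{\R^k}\prod_{a<b}(x_a-x_b)\sinh\pi(x_a-x_b)\prod_aw_\lambda(x_a)^L\,dx<\infty\,.
\]
\end{proposition}

\begin{proof}
Set~$u_j=(-1)^j\lambda/2$, and regard~$y^j$ as the spectrum of a matrix~$Y_j\in\mathcal P_{d_j}$. Then,
\[
e^{\lambda S/2}=\prod_{j=1}^N(\det Y_j/\det Y_{j-1})^{u_j/2}\,.
\]
The radial part of~$d^*Y$ on~$\mathcal P_d$ is~$C\Delta(y)\prod_ay_a^{-(d+1)/2}dy$. Since~$d_{j-1}+d_{j+1}+e_j=2d_j$, Proposition~\ref{prop:coord} can be rewritten as
\[
\mathcal Z(\lambda)=C\int_{\mathcal P_k}\big(\Q_{u_{N-k}}\cdots\Q_{u_{k+1}}(F_{(u_1,\dots,u_k)}\Omega)\big)\cdot F_{-(u_N,\dots,u_{N-k+1})}\,\Omega\;d^*Y\,,
\]
where the operators act on~$\mathcal P_k$, and are absent if~$k=L$. By Lemma~\ref{lem:cauchy} and~\eqref{eq:F}, the transform of~$F_{(u_1,\dots,u_k)}\Omega$ is
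\[
C\prod_{a<b}\cosh\tfrac\pi2(x_a-x_b)\prod_{j\le k}\prod_a\mathsf c(u_j-ix_a)\,,
\]
and similarly for the second factor. By Lemma~\ref{lem:Q}, each~$\Q_{u_j}$ multiplies the transform by~$C\prod_a\mathsf c(u_j-ix_a)$.

Stirling's formula gives~$|\mathsf c(u_j-ix)|\asymp e^{-\pi|x|/2}(1+|x|)^{-1/2}$, so all these transforms lie in~$L^2(\varpi)$. The conclusion follows from Parseval's identity, together with the equalities~$2\tanh s\cosh^2s=\sinh2s$ and~$\mathsf c(\frac\lambda2-ix)\,\mathsf c(-\frac\lambda2-ix)=w_\lambda(x)$.
\end{proof}

\begin{example}
The formula of Theorem~\ref{thm:exact} can be tested by hand for~$L=k=1$. Barnes' lemma gives~$\int w_\lambda=C/\cos(\pi\lambda/2)$, so its right-hand side is~$\pi\tan(\pi\lambda/2)$. This is twice the mean of~$\mu_\lambda$, as expected for a layer made of two commuting boosts.
\end{example}

\section{On the asymptotics of the Lyapunov exponents}\label{sec:as}

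We now prove the following statement, which covers a whole family of gaps.

\begin{theorem}\label{thm:as}
Fix~$\lambda\in(0,1)$ and an integer~$m\ge0$. As~$L\to\infty$, we have
\[
\Gamma_{L-m}=2L\,\mathbf f(\lambda)+\frac{\pi v}{2L}\Big[\frac13-m^2\Big(1+\frac1{2\log L}\Big)+o\Big(\frac1{\log L}\Big)\Big]\,,
\]
where~$\displaystyle\mathbf f(\lambda)=\int_0^\infty\frac{\sinh\lambda\omega}{2\cosh^2(\omega/2)\,(1-e^{-\omega})}\,d\omega$.
\end{theorem}

By~\eqref{eq:dict}, the cases~$m=0,1,2$ give Theorem~\ref{thm:main}, with
\begin{equation}\label{eq:finfty}
f_\infty=\tfrac12\E\log(2\sinh2J_{\rm vert})+\mathbf f(\lambda)\,.
\end{equation}
For instance, the i.i.d.\ model has~$v=1$ and~$f_\infty=\frac12\log2+\frac\pi4+\frac12$.

In Section~\ref{sub:loop}, we express the correction term exactly through second moments of linear statistics. Sections~\ref{sub:apriori} and~\ref{sub:conf} provide a priori estimates, and the moments are computed in Section~\ref{sub:proof}. We set
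\[
k=L-m\qquad\text{and}\qquad\ell=\tfrac1\pi\log L\,.
\]
From now on, constants may depend on~$\lambda$ and~$m$, but not on~$L$.

\subsection{The gas and its loop equations}\label{sub:loop}

Let~$\PP$ be the probability measure on~$\R^k$ whose density is proportional to the integrand of Theorem~\ref{thm:exact}. In the rest of the article,~$\E$ denotes its expectation. Set~$\theta=\pi\lambda/2$,~$w=w_\lambda$, and
\[
W(x)=\log(x\sinh\pi x)\,,\qquad\tau(x)=\tanh\pi x\,,\qquad\rho(x)=\frac{\cos\theta\cosh\pi x}{\sinh^2\pi x+\cos^2\theta}\,.
\]
The function~$\rho$ is a probability density, with distribution function and Fourier transform
\[
\Phi(x)=\frac12+\frac1\pi\arctan\frac{\sinh\pi x}{\cos\theta}\qquad\text{and}\qquad\hat\rho(\omega)=\frac{\cosh(\lambda\omega/2)}{\cosh(\omega/2)}\,.
\]
In particular, we have~$\partial_\lambda\rho=\frac v2(\tau\rho)'$. We recall the classical formulas
\begin{equation}\label{eq:Fourier}
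\log\frac{\sinh\pi x}{\pi x}=2\int_0^\infty\frac{1-\cos\omega x}{\omega(e^\omega-1)}\,d\omega\,,\qquad\log\Big|\frac{\Gamma(a+\frac{ix}2)}{\Gamma(a)}\Big|=-\int_0^\infty\frac{e^{-2a\omega}(1-\cos\omega x)}{\omega(1-e^{-2\omega})}\,d\omega\,.
\end{equation}
By the first one and Frullani's integral,
\[
W(x)-W(y)=2\int_0^\infty\frac{\cos\omega y-\cos\omega x}{\omega(1-e^{-\omega})}\,d\omega\,.
\]
Comparing with the second one shows that~$\log w+W*\rho$ is constant. Letting~$x\to\infty$ and using Stirling's formula, we find
\begin{equation}\label{eq:equil}
\log w=\log(4\pi^2)-W*\rho\,,\qquad(\log w)'(x)=-\pi\sgn x+O\big((1+|x|)^{-1}\big)\,.
\end{equation}
It follows that~$g:=\partial_\lambda\log w$ equals~$-\frac v2W*(\tau\rho)'$, and that~$\int g\rho=\mathbf f(\lambda)$. With the notations~$\Xi=\sum_a\delta_{x_a}$ and~$M=\Xi-L\rho$, Theorem~\ref{thm:exact} reads
\begin{equation}\label{eq:Gg}
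\Gamma_k=2L\,\mathbf f(\lambda)+2\,\E\int g\,dM\,.
\end{equation}

Let~$\A$ be the Fourier multiplier with symbol~$2\pi|\omega|/(1-e^{-|\omega|})$, so that~$\A\phi=(W*\phi')'$. For a smooth integrable function~$\phi$ whose derivatives decay at least as~$x^{-2}$, set
\[
Y(\phi)=\int(W*\phi')\,dM\,.
\]
For a function~$u$ which is bounded together with its derivatives, set
\[
\kappa_u(x,y)=(u(x)-u(y))\,W'(x-y)\qquad\text{and}\qquad Q_u=\frac12\iint\kappa_u\,dM\,dM\,.
\]
The kernel~$\kappa_u$ is smooth, and equals~$2u'$ on the diagonal.

We integrate by parts along the vector field~$\sum_au(x_a)\partial_a$. Its divergence with respect to~$\PP$ is
\[
\frac12\iint\kappa_u\,d\Xi\,d\Xi-L\int u\,(W*\rho)'\,d\Xi\,.
\]
Since~$\int\kappa_u(\cdot,y)\rho(y)\,dy=u\,(W*\rho)'-W*(u\rho)'$, this is equal to~$Q_u-Y(Lu\rho)$. We obtain the loop equations
\begin{equation}\label{eq:loop}
\E\,Y(Lu\rho)=\E\,Q_u\,,\qquad\E\big[Y(\phi)\,Y(Lu\rho)\big]=\E\int u\,\A\phi\,d\Xi+\E\big[Y(\phi)\,Q_u\big]\,.
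\end{equation}

\begin{lemma}\label{lem:quad}
For~$n\in\Z$, set~$\phi_n(x)=\big((x-in)^2+\frac14\big)^{-1}$. We have
\[
\Gamma_k=2L\,\mathbf f(\lambda)+\frac v{2L}\Big(-\pi m^2+\frac1{4\pi^3}\sum_{n\in\Z}\E\big[Y(\phi_n)^2\big]\Big)\,.
\]
Moreover,~$\int\phi_n\,\A\phi_n$ equals~$4\pi^4/3$ for~$n=0$, and vanishes for~$n\ne0$.
\end{lemma}

\begin{proof}
The first loop equation with~$u=\tau$ gives~$L\,\E\int g\,dM=-\frac v2\E\,Q_\tau$. The addition formula for~$\tanh$ and its expansion in partial fractions yield
\[
\kappa_\tau(x,y)=\pi-\pi\tau(x)\tau(y)-\frac1\pi\sum_{z\in i(\Z+\frac12)}\frac1{(x-z)(y-z)}\,.
\]
The symbol of~$\A^{-1}$ is~$\frac1{2\pi}\int_0^1e^{-s|\omega|}ds$, an average of Poisson kernels. From this, one finds
\[
W*\phi_0'=2\pi^2\tau\qquad\text{and}\qquad W*\phi_{\pm n}'=-\frac{2\pi}{x\mp i(n-\frac12)}\quad\text{for }n\ge1\,,
\]
the additive constants being fixed by the limits~$\pm\pi\int\phi_n$ at~$\pm\infty$. Since~$M$ has mass~$-m$, we get~$2Q_\tau=\pi m^2-\frac1{4\pi^3}\sum_nY(\phi_n)^2$. Together with~\eqref{eq:Gg}, this proves the first claim.

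For~$n\ne0$, the Fourier transform of~$\phi_n$ is supported in a half-line, so~$\int\phi_n\A\phi_n=0$. Finally,~$\hat\phi_0=2\pi e^{-|\omega|/2}$ gives~$\int\phi_0\A\phi_0=8\pi^2\int_0^\infty\omega(e^\omega-1)^{-1}d\omega=4\pi^4/3$.
\end{proof}

\subsection{Comparison with random matrices}\label{sub:apriori}

Set~$M_0=\Xi-k\rho$, which has mass zero. Set also~$\sN(x)=\Xi((x,\infty))$ and~$h_0=\sN-k(1-\Phi)$, so that~$\int f\,dM_0=\int f'h_0$. The main a priori estimate is the following.

\begin{proposition}\label{prop:AP}
For every~$p<\infty$ and~$\psi\in L^2(\R)$, we have~$\|\int\psi h_0\|_{L^p(\PP)}\le C_p\sqrt\ell\,\|\psi\|_2$.
\end{proposition}

We prove it by comparing~$\PP$ with the circular unitary ensemble. Let~$\QQ$ be the measure for which the points~$e^{2\pi i\Phi(x_a)}$ are the eigenvalues of a Haar unitary matrix of size~$k$. Its one-point density is~$k\rho$. Set~$q=e^{-\omega}$ and
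\[
U=\int_0^\infty\Big(\int\cos\omega x\,dM_0\Big)^2\frac{q}{1-q}\,\frac{d\omega}\omega\,,\qquad V=\int_0^\infty\Big(\int\sin\omega x\,dM_0\Big)^2\frac{q(3-q)}{1-q^2}\,\frac{d\omega}\omega\,.
\]

\begin{lemma}\label{lem:RN}
We have~$d\PP/d\QQ\le L^C\exp\big(U-V+m\int\log w\,dM_0\big)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:equil}, the density of~$\PP$ is proportional to
\[
\mathsf p=\pi^{k/2}\exp\Big(\sum_{a<b}W(x_a-x_b)-k\int W*\rho\,d\Xi+\frac{k^2}2\int\rho\,(W*\rho)+m\int\log w\,dM_0\Big)\,.
\]
Let~$z(x)$ be either~$e^{2\pi i\Phi(x)}$ or~$2\cos\pi\Phi(x)$. In both cases,~$\int\log|z(x)-z(y)|\rho(y)\,dy=0$. The kernel~$R_z(x,y)=W(x-y)-2\log|z(x)-z(y)|$ is smooth, and equals~$\log\pi-2\log|z'|$ on the diagonal. Therefore,
\begin{equation}\label{eq:p}
\mathsf p=\exp\Big(\frac12\iint R_z\,dM_0\,dM_0+m\int\log w\,dM_0\Big)\prod_{a<b}|z(x_a)-z(x_b)|^2\prod_a|z'(x_a)|\,.
\end{equation}
Terms of~$R_z$ which depend on a single variable do not contribute, and we omit them below.

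The first choice of~$z$ is a M\"obius function of~$\sinh\pi x$, so
\[
R_z=\log\big((x-y)\coth\tfrac\pi2(x-y)\big)-2\log\cosh\tfrac\pi2(x+y)\,.
\]
By~\eqref{eq:Fourier}, the functions~$\log(\frac{\pi x}2\coth\frac{\pi x}2)$ and~$\log\cosh\frac{\pi x}2$ are the integrals of~$2(1-\cos\omega x)/\omega$ against~$q/(1+q)$ and~$q/(1-q^2)$, respectively. Hence~$\frac12\iint R_z\,dM_0\,dM_0=U-V$. The two products in~\eqref{eq:p} give~$k!\,(2\pi)^k$ times the density of~$\QQ$. It thus remains to prove that~$\int\mathsf p\ge L^{-C}k!\,(2\pi)^k$.

For this, we use the second choice of~$z$. Set~$\alpha=\pi\Phi(x)$ and~$t=-\cos\alpha$. The measure~$\prod_{a<b}(2t_a-2t_b)^2\,d\alpha$ on~$(0,\pi)^k$ has mass~$\frac12k!\,(2\pi)^k$. Let~$\E'$ be the expectation for the normalized measure, which is the Chebyshev ensemble. As~$\int\log(2\sin\alpha)\rho=0$, Jensen's inequality reduces our task to the bound
\[
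\E'\Big[\frac12\iint R_z\,dM_0\,dM_0+\int(m\log w+\log\sin\alpha)\,dM_0\Big]\ge-C\ell\,.
\]
The one-point density in the variable~$\alpha$ is~$\frac1\pi(k+\sum_{j=1}^{k-1}\cos2j\alpha)$. This gives~$|\E'h_0|\le C\min(1,k\sin\alpha)$, whose integral in~$x$ is~$O(\ell)$. Since~$\log w$ and~$\log\sin\alpha$ are Lipschitz in~$x$, the linear term is~$O(\ell)$.

For the quadratic term, write~$\tau=G(t)$ with~$G(t)=t\cos\theta\,(1-t^2\sin^2\theta)^{-1/2}$. Then,
\[
R_z=-\log\frac{\sinh\pi(x-y)}{x-y}+2\log\frac{G(t(x))-G(t(y))}{t(x)-t(y)}\,.
\]
The first kernel has a non-negative contribution, by~\eqref{eq:Fourier}. The second is a smooth function on~$[-1,1]^2$, so its Chebyshev coefficients decay faster than any power. The mean of~$\int\cos j\alpha\,dM_0$ is~$0$ or~$\frac12$. By the Christoffel--Darboux formula, its variance is at most the squared Lipschitz constant~$j^4$ of the~$j$-th Chebyshev polynomial. The second kernel therefore contributes~$O(1)$.
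\end{proof}

\begin{lemma}\label{lem:CUE}
\begin{enumerate}[(i)]
\item For real~$f\in H^1(\R)$, we have~$\log\E_\QQ\,e^{\int f\,dM_0}\le C\|f\|_{H^1}^2$.
\item For every~$p\ge0$, we have~$\E_\QQ\,e^{p\int\log w\,dM_0}\le L^{C_p}$.
\item We have~$\E_\QQ\,e^{9U/8}\le L^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let~$f$ be a continuous real function on the circle, with Fourier coefficients~$f_n$. The normalized Toeplitz determinants of~$e^f$ increase to their strong Szeg\H o limit~\cite[Chapters~2 and~6]{Sim}. In other words,
\[
\log\E_\QQ\,e^{\int f\,dM_0}\le\sum_{n\ge1}n|f_n|^2\,.
\]
The right-hand side is at most~$\frac1{4\pi}$ times the Dirichlet energy of any extension of~$f$ to the disc. The map~$x+iy\mapsto\sinh\pi(x+iy)$ identifies the strip~$0<y<\frac12$ with a slit half-plane, gluing~$x+\frac i2$ to~$-x+\frac i2$. The extension~$f(x)(1-2y)$ gives~(i). If~$f$ is even, Lipschitz and eventually constant, the extension~$f(x)$ gives
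\begin{equation}\label{eq:even}
\log\E_\QQ\,e^{\int f\,dM_0}\le\frac1{4\pi}\int_0^\infty f'^2\,.
\end{equation}

The function~$\log w$ is even, Lipschitz, and decreasing in~$|x|$. With~$f(x)=\log w(\min(|x|,\ell))$, we thus have~$\int\log w\,dM_0\le\int f\,dM_0+C$. So~(ii) follows from~\eqref{eq:even}.

For~(iii), let~$U_t$ be defined as~$U$, but with~$\cos\omega x$ replaced by~$\cos(\omega\min(|x|,t))$. Let~$\mathsf B$ be a Brownian motion, and consider the Gaussian field
\[
f(x)=\sqrt3\int_0^\infty\frac{\cos\omega x-1}{\sqrt{\omega(e^\omega-1)}}\,d\mathsf B_\omega\,.
\]
Then~$e^{3U_t/2}$ is the average over~$\mathsf B$ of~$\exp\int f(\min(|x|,t))\,dM_0$. By~\eqref{eq:even}, we get
\[
\E_\QQ\,e^{3U_t/2}\le\det(1-A)^{-1/2}\,,
\]
where~$2\pi A$ is the covariance operator of~$f'$ on~$L^2(0,t)$. The operator~$A$ is a compression of the multiplier~$\frac34\omega/(e^\omega-1)$ for the sine transform. Hence~$\|A\|\le\frac34$ and~$\tr A\le\frac{\pi t}8+C$. Since~$-\frac12\log(1-a)\le a$ on~$[0,\frac34]$, we obtain~$\E_\QQ\,e^{3U_t/2}\le Ce^{\pi t/8}$.

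Let~$x_*=\max_a|x_a|$. If~$t\ge\max(x_*,\ell)$, then~$h_0$ has bounded~$L^2$ norm outside~$[-t,t]$. In this case~$\sqrt U\le\sqrt{U_t}+C$, and so~$\frac98U\le\frac54U_t+C$. Furthermore, we have~$\QQ(x_*>t-1)\le Ce^{-\pi(t-\ell)}$. By H\"older's inequality,
\[
\E_\QQ\,e^{9U/8}\le C\sum_{t\ge\ell,\;t\in\Z}\big(e^{\pi t/8}\big)^{5/6}\big(e^{-\pi(t-\ell)}\big)^{1/6}\le L^C\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:AP}]
Lemmas~\ref{lem:RN} and~\ref{lem:CUE} and H\"older's inequality give
\[
\E\,e^{(U+V)/32}\le L^C\qquad\text{and}\qquad\E\,e^{\pm\int f\,dM_0}\le L^C\quad\text{if }\|f\|_{H^1}\le\sqrt\ell\,.
\]
Hence~$\|U+V\|_{L^p}\le C_p\ell$ and~$\|\int f\,dM_0\|_{L^p}\le C_p\sqrt\ell\,\|f\|_{H^1}$. Split~$\psi$ into its frequencies~$|\omega|\le1$ and~$|\omega|>1$. The first part pairs with~$h_0$ to at most~$C\|\psi\|_2\sqrt{U+V}$. The second part is the derivative of a function~$f$ with~$\|f\|_{H^1}\le C\|\psi\|_2$.
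\end{proof}

Since~$M=M_0-m\rho$, the proposition implies that
\begin{equation}\label{eq:lin}
\Big\|\int f\,dM\Big\|_{L^p}\le C_p\big(\sqrt\ell\,\|f'\|_2+\|f\|_\infty\big)\,.
\end{equation}
By~\eqref{eq:equil}, we also have
\begin{equation}\label{eq:Y}
Y(\phi)=\int(\A\phi)\,h_0-m\int\phi\,(\log w)'\,,\qquad\|Y(\phi)\|_{L^p}\le C_p\big(\sqrt\ell\,\|\phi\|_{H^1}+\|\phi\|_1\big)\,.
\end{equation}

\begin{lemma}\label{lem:Qu}
If~$u$ is supported in~$[-\ell,\ell]$, then~$\|Q_u\|_{L^2}\le C\ell^2\|u\|_{C^7}$.
\end{lemma}

\begin{proof}
Set~$h=h_0+m(\Phi-\frac12)$. We have~$\int f\,dM=\int f'h$ whenever~$f'$ is integrable and~$f$ has opposite limits at~$\pm\infty$. Applying this in each variable gives
\[
2Q_u=\iint K(x,y)\,h(x)h(y)\,dx\,dy\,,\qquad\text{with}\quad K=\partial_x\partial_y\kappa_u\,.
\]
The kernel~$K$ vanishes unless~$|x|\le\ell$ or~$|y|\le\ell$. Its derivatives of order at most two in each variable are bounded by~$C\|u\|_{C^7}/(1+(x-y)^2)$. Cut~$K$ with a partition of unity at unit scale, and expand each piece in a Fourier series. This writes~$K$ as a sum of products of bounded functions with supports of bounded length, with coefficients of total size at most~$C\ell\|u\|_{C^7}$. By Proposition~\ref{prop:AP} with~$p=4$, each product contributes~$O(\ell)$.
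\end{proof}

\subsection{Confinement}\label{sub:conf}

The corrections of order~$1/\log L$ depend on the length of the gas, which we now bound.

\begin{lemma}\label{lem:conf}
For every~$\delta>0$, we have~$\PP(\max_a|x_a|>(1+\delta)\ell)\to0$.
\end{lemma}

\begin{proof}
By symmetry, we only consider the right end. Apply Proposition~\ref{prop:AP} to the indicator function of~$[\ell,(1+\frac\delta2)\ell]$. Since~$\sN$ is non-increasing, we get~$\E\,\sN((1+\frac\delta2)\ell)\le C_\delta$. So for any fixed~$j_0$, there are at most~$j_0$ particles beyond~$(1+\frac\delta2)\ell$, except with probability~$C_\delta/j_0$.

Divide~$[(1+\frac\delta2)\ell,(1+\delta)\ell]$ into~$j_0$ equal intervals. If one of these particles lies beyond~$(1+\delta)\ell$, then one of the intervals is empty. It is therefore enough to fix one of the intervals~$I=[\alpha,\alpha+4R]$, and to show that the event
\[
\mathcal B=\{I\text{ is empty, and }j\ge1\text{ particles lie to its right}\}
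\]
has vanishing probability. Here~$R\asymp\ell$, and constants may depend on~$\delta$ and~$j_0$.

Let~$\zeta$ be a smooth function with values in~$[0,1]$, equal to~$1$ on~$(-\infty,\alpha]$ and to~$0$ on~$[\alpha+R,\infty)$, with~$|\zeta'|\le C/R$. Note that~$L\rho\le CL^{-\delta/2}e^{-\pi(x-\alpha)}$ on~$[\alpha,\infty)$. On~$\mathcal B$, the force exerted at a point~$x\ge\alpha+2R$ by the left particles and by the potential is therefore
\[
\sum_{x_b<\alpha}W'(x-x_b)+L(\log w)'(x)=-\pi(m+j)+Z(x)+o(1)\,,
\]
uniformly in~$x$, where
\[
Z(x)=\int\big(W'(x-y)-\pi\big)\zeta(y)\,dM(y)\,.
\]
We have~$Z(+\infty)=0$. Moreover,~$|W''(d)|\le Cd^{-2}$ and~$|W'''(d)|\le Cd^{-3}$ for~$d\ge1$. By~\eqref{eq:lin}, this gives~$\E|Z'(x)|\le C(x-\alpha)^{-2}$, and so~$\E\sup_{x\ge\alpha+2R}|Z(x)|\le C/R$.

Outside an event of vanishing probability, the force on~$\mathcal B$ is thus at most~$-3$ throughout~$[\alpha+2R,\infty)$. Translating the~$j$ right particles by~$-2R$ then multiplies the density by at least~$e^{6R}$. This operation is injective and preserves Lebesgue measure. Hence~$\PP(\mathcal B)\le e^{-6R}+o(1)$.
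\end{proof}

\subsection{Proof of Theorem~\ref{thm:as}}\label{sub:proof}

By Lemma~\ref{lem:quad}, and since~$\log L=\pi\ell$, we have to show that
\begin{equation}\label{eq:goal}
\sum_{n\in\Z}\E\big[Y(\phi_n)^2\big]=\frac{4\pi^4}3-\frac{2\pi^3m^2}\ell+o\Big(\frac1\ell\Big)\,.
\end{equation}
Fix~$\delta\in(0,\frac14)$. Let~$\zeta$ be a smooth function of~$x/\ell$ with values in~$[0,1]$, equal to~$1$ for~$|x|\le(1-2\delta)\ell$ and to~$0$ for~$|x|\ge(1-\delta)\ell$. Write
\[
\phi_n=\chi_n+\phi_n^o\,,\qquad\chi_n=\zeta\phi_n\,,\qquad r_n=\ell+|n|\,.
\]
Since~$|\phi_n(x)|\asymp(1+x^2+n^2)^{-1}$, we have
\begin{equation}\label{eq:norms}
\|\phi_n^o\|_1\le Cr_n^{-1}\,,\qquad\|\phi_n^o\|_2\le Cr_n^{-3/2}\,,\qquad\|(\phi_n^o)'\|_2=o(r_n^{-3/2})\,.
\end{equation}
Here and below,~$o(\cdot)$ refers to the limit~$L\to\infty$ with~$\delta$ fixed, uniformly in~$n$, and~$C$ does not depend on~$\delta$.

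\emph{The bulk.} The function~$u=\chi_n/(L\rho)$ satisfies~$\|u\|_{C^7}\le C_\delta L^{-\delta}(1+n^2)^{-1}$. Apply the second loop equation~\eqref{eq:loop} to this function and to~$\phi=\phi_n+\phi_n^o$. Writing~$\Xi=L\rho+M$, we get
\[
\E\big[Y(\phi_n)^2\big]-\E\big[Y(\phi_n^o)^2\big]=\int\chi_n\A\phi+\E\int u\,\A\phi\,dM+\E\big[Y(\phi)Q_u\big]\,.
\]
By~\eqref{eq:lin},~\eqref{eq:Y} and Lemma~\ref{lem:Qu}, the last two terms are at most~$C_\delta\ell^3L^{-\delta}(1+n^2)^{-1}$ in modulus. The first one equals~$\int\phi_n\A\phi_n-\int\phi_n^o\A\phi_n^o$, and the second of these integrals is~$O(r_n^{-3})$ by~\eqref{eq:norms}. Summing over~$n$ and using Lemma~\ref{lem:quad}, we obtain
\begin{equation}\label{eq:bulk}
\sum_n\E\big[Y(\phi_n)^2\big]=\frac{4\pi^4}3+\sum_n\E\big[Y(\phi_n^o)^2\big]+O(\ell^{-2})\,.
\end{equation}

\emph{The two ends.} We evaluate~$Y(\phi_n^o)$ using~\eqref{eq:Y}. By~\eqref{eq:equil}, its deterministic part is
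\[
\pi m\int_{|x|>\ell}\phi_n\sgn x\,dx+\frac{O(\delta)+o(1)}{r_n}=\frac{2\pi i\,mn}{\ell^2+n^2}+\frac{O(\delta)+o(1)}{r_n}\,.
\]
To bound its random part~$\int(\A\phi_n^o)h_0$ in~$L^2(\PP)$, we cut~$\A\phi_n^o$ into three pieces.
\begin{itemize}
\item The symbol of~$\A-2\pi$ is~$O(|\omega|)$. By~\eqref{eq:norms} and Proposition~\ref{prop:AP}, the piece~$(\A-2\pi)\phi_n^o$ contributes~$o(1/r_n)$.
\item The restriction of~$2\pi\phi_n^o$ to~$|x|\le(1+\delta)\ell$ has~$L^2$ norm at most~$C\sqrt{\delta\ell}\,r_n^{-2}$. It contributes at most~$C\sqrt\delta/r_n$.
\item Consider the restriction of~$2\pi\phi_n^o$ to~$|x|>(1+\delta)\ell$. If this region contains no particle, then~$|h_0|\le Ce^{-\pi(|x|-\ell)}$ there, and the contribution is~$O(L^{-\delta}r_n^{-2})$. The opposite event has vanishing probability, by Lemma~\ref{lem:conf}. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:AP} with~$p=4$, it contributes~$o(1/r_n)$.
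\end{itemize}
Altogether, we have
\[
\E\big[Y(\phi_n^o)^2\big]=-\frac{4\pi^2m^2n^2}{(\ell^2+n^2)^2}+\frac{O(\sqrt\delta)+o(1)}{r_n^2}\,.
\]
Finally,~$\sum_nn^2(\ell^2+n^2)^{-2}\sim\frac\pi{2\ell}$ and~$\sum_nr_n^{-2}\le C/\ell$. Inserting this into~\eqref{eq:bulk}, and letting~$\delta\to0$ after~$L\to\infty$, we obtain~\eqref{eq:goal}. This proves Theorem~\ref{thm:as}, and with it Theorem~\ref{thm:main}.\qed

\end{document}
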